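\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sp}{\mathbf{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{A sharp H\"older threshold for the Dirac spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirac spectrum of a closed spin manifold of dimension at least three depends continuously on the metric in the $C^\alpha$ topology if and only if $\alpha>\frac12$. At the exponent $\frac12$, and so also in $C^0$, small perturbations of any metric can add an arbitrary 3--form to the Dirac operator, imitate the Dirac operator of any sufficiently long metric, and create harmonic spinors.
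\end{abstract}

\maketitle

\section{Introduction}
One expects two Riemannian metrics that measure nearly the same lengths to have nearly the same eigenvalues. For the Laplacian on functions this follows from the min--max principle, and \cite{Dod} proved it for the Hodge Laplacian in every degree.

We study the corresponding problem for the spin Dirac operator $D_g$: \emph{is its spectrum continuous under $C^0$ convergence of the metric, and if not, how much regularity is needed?} The argument of \cite{Dod} relies on the de Rham complex, which does not depend on the metric and has no counterpart for spinors. The following is known.
\begin{itemize}
\item $C^1$ metrics: the eigenvalues are continuous in the $C^1$ topology by \cite[Proposition 7.1]{Bar}, which builds on \cite{BG}. Refinements in the same topology appear in \cite{Now} and recently in \cite{Lat}.
\item Bounded curvature: \cite{Lott} controls the eigenvalues under $C^0$ deformations along which the curvature stays bounded.
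\item Bounded derivatives: \cite{BMR} proved Riesz continuity of $D_g$ under $C^0$ perturbations whose first derivatives stay bounded.
\item Sobolev metrics: \cite{CHS} develops the analysis of $D_g$ for $W^{1,p}$ metrics with $p$ larger than the dimension.
\end{itemize}

Each of these results controls at least one full derivative of the metric. In this paper we solve the problem on the whole H\"older scale, for every closed spin manifold of dimension at least three. Anything more than half a derivative is enough, and half a derivative is never enough.

Throughout, $M$ is a closed connected spin manifold of dimension $n\geq3$, all metrics are smooth, and H\"older norms refer to a fixed finite atlas. We say that the spectra of operators $T_j$ \emph{converge} to the spectrum of $T$ if, in every bounded interval whose endpoints are not eigenvalues of $T$, the operators $T_j$ and $T$ have the same number of eigenvalues for large $j$, counted with multiplicity.

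The closest earlier work on the side of instability is \cite{DLV}, which computes to second order how the zero eigenvalue of the flat 3--torus moves with the metric and gives explicit helical examples. Discontinuity in $C^0$ at that particular metric can be extracted from those examples by raising their frequency (see \S\ref{sec:torus}).

\subsection{Main results}

\begin{theorem}\label{thm:threshold}
Let $0\leq\alpha<1$, and give the space of metrics on $M$ the $C^\alpha$ topology. If $\alpha>\frac12$, then the spectrum of $D_g$ is continuous at every metric. If $\alpha\leq\frac12$, then it is continuous at no metric.
\end{theorem}

The second assertion follows from a flexibility theorem in the spirit of \cite{Nash}. A \emph{potential} is a sum of smooth real differential forms of degrees $3,7,11,\dots$. It acts on spinors by Clifford multiplication, and this action is symmetric. Given metrics $g$ and $h$, let $\mu_1,\dots,\mu_n$ be the square roots of the eigenvalues of $h$ with respect to $g$. We say that $h$ \emph{dominates} $g$ if at every point
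\begin{equation}\label{eqn:dom}
1\leq\mu_i\leq\prod_{j\neq i}\mu_j\qquad\text{for all } i.
\end{equation}
Since $n\geq3$, every metric dominates $g$ after multiplication by a large constant.

\begin{theorem}\label{thm:flex}
Suppose that $h$ dominates $g$, and let $V$ be a potential. There are metrics $g_j$ with the same volume form as $g$ so that $g_j\to g$ in $C^{1/2}$ and
\[ D_{g_j}\to D_h+V. \]
In particular, the spectra of $D_{g_j}$ converge to the spectrum of $D_h+V$.
\end{theorem}

Here the operators converge in the norm resolvent sense after pointwise identifications of the spinor bundles, as defined in \S\ref{sec:gauge}. The Hodge spectra of the same metrics $g_j$ converge to those of $g$ by \cite{Dod}. We describe four consequences.

\subsubsection{Conformal factors}
Within a conformal class, condition \eqref{eqn:dom} is optimal.

\begin{theorem}\label{thm:conf}
Let $f\in C^\infty(M)$. There are metrics $g_j\to g$ in $C^0$ with $D_{g_j}\to D_{e^{2f}g}$ if and only if $f\geq0$.
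\end{theorem}

\cite{GG} found unit volume metrics with arbitrarily small nonzero Dirac eigenvalues. Taking $h$ to be a large multiple of $g$ in Theorem \ref{thm:flex} gives any number of small eigenvalues, arbitrarily close to any metric and without changing its volume form.

\subsubsection{Spectral gaps}
Lower bounds for the scalar curvature pass to $C^0$ limits by \cite{Gro,Bam}, and a positive lower bound gives a spectral gap for $D_g$. The gap itself does not pass to limits.

\begin{theorem}\label{thm:gap}
Suppose that some metric on $M$ has invertible Dirac operator. Then for every metric $g$ there are $c>0$ and metrics $g_j\to g$ in $C^{1/2}$ with $D_{g_j}^2\geq c$ for all $j$.
\end{theorem}

By \cite[Theorem 1.1]{ADH}, the hypothesis holds whenever the $\mathrm{KO}$--valued index of $M$ vanishes. For example, $g$ may be a flat metric on $T^n$ with parallel spinors.

\subsubsection{Translating the spectrum}
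When $n\equiv3\pmod4$, the volume form is a potential that acts as a scalar.

\begin{theorem}\label{thm:shift}
If $n\equiv3\pmod4$, then for every metric $g$ and every $c\in\R$ there are metrics $g_j\to g$ in $C^{1/2}$ whose Dirac spectra converge to $\mathrm{spec}(D_g)+c$.
\end{theorem}

\subsubsection{Harmonic spinors}
Metrics with harmonic spinors were constructed in \cite{Hit,Bar,CSS} using diffeomorphisms or connected sums. When the index vanishes, they form a nowhere dense set in the $C^1$ topology by \cite{ADH}. This changes at the exponent $\frac12$.

\begin{theorem}\label{thm:dense}
The metrics on $M$ that have a nonzero harmonic spinor are dense in the $C^{1/2}$ topology. They form a closed set in the $C^\alpha$ topology for $\frac12<\alpha<1$.
\end{theorem}

In particular, the round metric on $S^n$ is a $C^{1/2}$ limit of metrics with harmonic spinors.

\subsection{Strategy and discussion}
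We start from the idea behind the stable 2--systole bounds of Stryker \cite{Str}. The curvature of a Hermitian line bundle can be prescribed freely within its cohomology class, so its contribution to a Dirac operator can be designed exactly. In \cite{Str} the bundle twists the spinors, and its curvature is chosen as small as possible.

We instead build the line bundle into the metric, and we choose its curvature to be large. On a circle bundle with connection form $\theta$ and fibers of length $2\pi\ell$, the curvature enters the untwisted Dirac operator through the 3--form $-\frac14\ell^2\theta\wedge d\theta$ (see \cite{Hit,AB}). We prescribe an exact curvature form of frequency $\lambda$ and size $\lambda^{1/2}$, which has a primitive of size $\lambda^{-1/2}$. We let $\ell$ oscillate in phase with the curvature, with amplitude $\lambda^{-1/2}$. The metric then barely moves, while the 3--form has a nonzero average. The computation only involves a coframe, so it can be carried out in any chart of any manifold.

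This produces every potential of degree three. Oscillating potentials then produce potentials of higher degree as commutators, in the way that oscillating controls produce Lie brackets \cite{SL}. Oscillating potentials of larger amplitude slow down the Dirac operator in two directions, an effect known for graphene in a periodic potential \cite{BF}. We reach $h$ by decomposing the change of metric into such elementary steps, following the scheme of \cite{Nash}. A related instance of flexibility for spinors is the $h$--principle for coclosed $G_2$--structures in \cite{CN}.

Our results leave two things undecided:
\begin{enumerate}
\item which metrics $h\geq g$ that violate \eqref{eqn:dom} occur as limits (the inequality $h\geq g$ is necessary by Proposition \ref{prop:necessary}), and
\item what happens under a uniform lower bound for the scalar curvature of $g_j$.
\end{enumerate}

\subsection{Organization}
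\S\ref{sec:conv} sets up the notion of convergence. \S\ref{sec:holder} proves continuity above the exponent $\frac12$. \S\ref{sec:line} computes the term contributed by a line bundle, and \S\ref{sec:torus} works it out on the 3--torus. The three oscillatory constructions are in \S\ref{sec:osc}, and \S\ref{sec:main} deduces the theorems. The appendix contains a surgery lemma that is needed only for Theorem \ref{thm:dense}.

\section{Convergence of Dirac operators}\label{sec:conv}

\subsection{Spinor bundles}
We use the conventions of \cite{LM}. The real Clifford algebra $\Cl_n$ has anticommuting generators $\gamma_1,\dots,\gamma_n$ with $\gamma_i^2=-1$. We write $\Sp_g$ for the complex spinor bundle of $g$.

Everything in \S\ref{sec:conv}, \S\ref{sec:holder} and \S\ref{sec:osc} applies equally to the bundle with fiber $\Cl_n$ of \cite[Chapter II, \S7]{LM}, which we complexify when taking resolvents. That bundle is graded and has a right action of $\Cl_n$, and $D_g+V$ is odd and $\Cl_n$--linear on it. We use it only for Theorem \ref{thm:dense}.

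\subsection{Gauges}\label{sec:gauge}
Let $b:(TM,g)\to(TM,h)$ be a bundle isometry that is joined to the identity through bundle automorphisms. It lifts to the spin structure. Multiplying the induced map of spinors by $(dv_g/dv_h)^{1/2}$ gives a unitary operator $U:L^2(\Sp_g)\to L^2(\Sp_h)$, which we call a \emph{gauge}. Gauges commute with functions and conjugate potentials to potentials. On the bundle with fiber $\Cl_n$ they are even and $\Cl_n$--linear. The identification of \cite{BG} is the case where $b$ is symmetric and positive.

\begin{definition}
For metrics $g,h$ and potentials $V,W$, let
\[ \dist\big((g,V),(h,W)\big)\coloneq\inf_U\big\|U(D_g+V-i)^{-1}U^{-1}-(D_h+W-i)^{-1}\big\|, \]
where $U$ ranges over all gauges. We write $D_{g_j}+V_j\to D_h+W$ if this distance tends to zero.
\end{definition}

The triangle inequality holds for $\dist$. Since the resolvents are compact, convergence in this sense implies convergence of the spectra.

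\subsection{Averaging}

\begin{lemma}\label{lem:average}
Let $T=D_g+V$, and let $T_j=T+A_j\circ\nabla+B_j$ be symmetric differential operators, where $A_j:T^*M\otimes\Sp_g\to\Sp_g$ and $B_j:\Sp_g\to\Sp_g$ are smooth bundle maps. Suppose that $|A_j|\leq\frac12$ in operator norm, that the $B_j$ are uniformly bounded, and that $A_j$ and $B_j$ tend to zero weakly in $L^2$. Then $(T_j-i)^{-1}\to(T-i)^{-1}$ in norm.
\end{lemma}
\begin{proof}
Each $T_j$ is elliptic, hence self-adjoint with domain $H^1$. The Lichnerowicz formula gives
\[ \|\nabla\psi\|\leq\|D_g\psi\|+C\|\psi\|\leq\|T_j\psi\|+\tfrac12\|\nabla\psi\|+C'\|\psi\|, \]
so the maps $(T_j-i)^{-1}:L^2\to H^1$ are uniformly bounded.

Let $\|\phi_j\|=1$ and $\psi_j=(T_j-i)^{-1}\phi_j$. Any subsequence has a further subsequence along which $\phi_j\rightharpoonup\phi$ weakly and $\psi_j\to\psi$ strongly in $L^2$. For smooth $\zeta$ we have $T_j\zeta\rightharpoonup T\zeta$. We can therefore pass to the limit in $\langle\psi_j,(T_j+i)\zeta\rangle=\langle\phi_j,\zeta\rangle$, and we obtain $\psi=(T-i)^{-1}\phi$. By compactness, $(T-i)^{-1}\phi_j$ also tends to $\psi$. As the $\phi_j$ were arbitrary, the lemma follows.
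\end{proof}

We verify the weak convergence by the Riemann--Lebesgue lemma. If $G(x,s)$ is smooth and $2\pi$--periodic in $s$, and $du\neq0$, then $G(x,\lambda u(x))$ converges weakly as $\lambda\to\infty$ to the mean of $G$ in $s$.

\section{Spinors and H\"older metrics}\label{sec:holder}

\subsection{The Dirac operator in a frame}
For a local coframe $e=(e^1,\dots,e^n)$, define the 3--form
\[ \omega(e)\coloneq\sum_ie^i\wedge de^i. \]

\begin{lemma}\label{lem:frame}
Let $E_1,\dots,E_n$ be an oriented local $g$--orthonormal frame with dual coframe $e$. Let $U$ be the gauge induced by $b:(TM,g)\to(TM,h)$. In the trivialization of $\Sp_h$ given by the frame $(bE_i)$,
\begin{equation}\label{eqn:frame}
UD_gU^{-1}=\sum_i\gamma_i\Big(E_i+\tfrac12\dv_hE_i\Big)-\frac14\sum_{i<j<k}\omega(e)(E_i,E_j,E_k)\,\gamma_i\gamma_j\gamma_k.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma_{ijk}=g(\nabla_{E_i}E_j,E_k)$. In the trivialization of $\Sp_g$ given by $(E_i)$,
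\[ D_g=\sum_i\gamma_iE_i+\frac14\sum_{i,j,k}\Gamma_{ijk}\gamma_i\gamma_j\gamma_k. \]
The terms with a repeated index add up to $\frac12\sum_j(\dv_gE_j)\gamma_j$. The other terms give the last sum in \eqref{eqn:frame}, because $de^j=\sum_{i,k}\Gamma_{ijk}e^i\wedge e^k$ and so $\omega(e)=-\sum\Gamma_{ijk}e^i\wedge e^j\wedge e^k$. Finally, conjugation by $(dv_g/dv_h)^{1/2}$ turns $E_i+\frac12\dv_gE_i$ into $E_i+\frac12\dv_hE_i$.
\end{proof}

\subsection{Continuity above one half}

\begin{proposition}\label{prop:cont}
Fix $\frac12<\alpha<1$, a metric $g$, and a potential $V$. If $g'$ is sufficiently close to $g$ in $C^\alpha$, then
\[ \dist\big((g',V),(g,V)\big)\leq C\|g'-g\|_{C^\alpha}. \]
The estimate holds for the gauge of \cite{BG}, uniformly for $V$ in a compact set.
\end{proposition}
\begin{proof}
Multiplication by $f\in C^\alpha$ is bounded on $H^{1/2}$ with norm at most $C\|f\|_{C^\alpha}$. Indeed, the squared seminorm of $H^{1/2}$ is $\iint|\psi(x)-\psi(y)|^2|x-y|^{-n-1}$, and $|x-y|^{2\alpha-n-1}$ is locally integrable in $y$. By duality, the same bound holds on $H^{-1/2}$.

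Let $U$ be the gauge of \cite{BG} from $g'$ to $g$, and put $T'=U(D_{g'}+V)U^{-1}$ and $T=D_g+V$. Fix a chart and a $g$--orthonormal frame on it. The corresponding $g'$--orthonormal frame is a smooth function of $(x,g'(x))$. By \eqref{eqn:frame}, $T'$ is therefore a finite sum of terms $A\partial_k$, $A\,(\partial_kB)$ and $A$, where $A$ and $B$ are smooth matrix functions of $(x,g'(x))$. We write
\[ A\,(\partial_kB)=A\circ\partial_k\circ B-AB\circ\partial_k. \]
Replacing $g'$ by $g$ changes $A$ and $B$ by $O(\|g'-g\|_{C^\alpha})$ in $C^\alpha$, and $\partial_k$ maps $H^{1/2}$ to $H^{-1/2}$. A partition of unity now gives
\[ \|T'-T\|_{H^{1/2}\to H^{-1/2}}\leq C\|g'-g\|_{C^\alpha}. \]
Since $T-i:H^{1/2}\to H^{-1/2}$ is an isomorphism, the estimate follows from the Neumann series.
\end{proof}

\section{Curvature of line bundles as a potential}\label{sec:line}
Let $\theta$ be the connection form on the unit circle bundle of a Hermitian line bundle. If $\ell\theta$ belongs to an orthonormal coframe, then it contributes $\ell^2\theta\wedge d\theta$ to the 3--form $\omega$. Adding a 1--form from the base to $\theta$ changes the curvature $d\theta$ by any exact form we like (compare \cite[Lemma 4.1]{Str}).

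The next lemma performs this change on an arbitrary coframe, with $e^2$ in the role of the connection form. We rescale $e^1$ to preserve the volume form, and we allow a rotation.

\begin{lemma}\label{lem:line}
Let $e$ be a local coframe, let $\ell>0$, $a$, $\varphi$ be functions, and put $\theta=e^2+ae^1$. Define
\[ \hat e^1=\cos\varphi\;\ell^{-1}e^1+\sin\varphi\;\ell\theta,\qquad \hat e^2=-\sin\varphi\;\ell^{-1}e^1+\cos\varphi\;\ell\theta, \]
and $\hat e^i=e^i$ for $i\geq3$. Then $\hat e^1\wedge\hat e^2=e^1\wedge e^2$, and
\begin{equation}\label{eqn:line}
\omega(\hat e)=\omega(e)+e^1\wedge e^2\wedge(\ell^2da-2\,d\varphi)+\mathcal E,
\end{equation}
where $\mathcal E$ contains no derivatives of $\ell,a,\varphi$ and vanishes where $\ell=1$ and $a=0$.
\end{lemma}
\begin{proof}
The first claim is immediate. When $\varphi=0$, the first two summands of $\omega(\hat e)$ are $\ell^{-2}e^1\wedge de^1$ and $\ell^2\theta\wedge d\theta$. Since $d\theta=de^2+a\,de^1+da\wedge e^1$, we get \eqref{eqn:line} with
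\[ \mathcal E=(\ell^{-2}-1)\,e^1\wedge de^1+\ell^2\theta\wedge(de^2+a\,de^1)-e^2\wedge de^2. \]
The rotation adds $\hat e^1\wedge d\varphi\wedge\hat e^2-\hat e^2\wedge d\varphi\wedge\hat e^1=-2\,e^1\wedge e^2\wedge d\varphi$.
\end{proof}

The dual frame has $\hat E_i=E_i$ for $i\geq3$, and
\begin{equation}\label{eqn:dual}
\begin{aligned}
\hat E_1&=\cos\varphi\;\ell(E_1-aE_2)+\sin\varphi\;\ell^{-1}E_2,\\
\hat E_2&=-\sin\varphi\;\ell(E_1-aE_2)+\cos\varphi\;\ell^{-1}E_2.
\end{aligned}
\end{equation}
Thus the divergences of the $\hat E_i$ involve derivatives of $\ell,a,\varphi$ only along $E_1$ and $E_2$.

\section{Digression: The 3--torus}\label{sec:torus}
On the torus, the effect of the curvature can be computed exactly, as in \cite{DLV}. View $T^3=(\R/2\pi\Z)^3$, with coordinates $(x,y,u)$ and the trivial spin structure, as the unit circle bundle of the trivial line bundle over the $(x,u)$--torus. Prescribe the curvature $a'(u)\,du\wedge dx$ and the fiber length $2\pi\ell(u)$ by setting
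\[ g=\ell^{-2}dx^2+\ell^2(dy+a\,dx)^2+du^2. \]
Choose the spinor module on which $\gamma_1\gamma_2\gamma_3=-1$. By Lemmas \ref{lem:frame} and \ref{lem:line}, $D_g$ acts on spinors that depend only on $u$ as $\gamma_3\partial_u+\frac14\ell^2a'$. Its spectrum therefore contains
\begin{equation}\label{eqn:area}
\Z+\frac1{8\pi}\int_0^{2\pi}\ell^2\,da.
\end{equation}
By \cite{You}, an integral $\int p\,dq$ is continuous in $(p,q)\in C^\alpha\times C^\alpha$ when $\alpha>\frac12$. This explains the exponent in Theorem \ref{thm:threshold}. The failure at the endpoint is shown by the following classical lacunary series.

\begin{lemma}\label{lem:profile}
There are smooth $2\pi$--periodic functions $p,q$ with arbitrarily small $C^{1/2}$ norm so that $pq'$ has mean $1$.
\end{lemma}
\begin{proof}
Take
\[ p(s)=K^{-1/2}\sum_{k=1}^K2^{-k}\cos(4^ks),\qquad q(s)=2K^{-1/2}\sum_{k=1}^K2^{-k}\sin(4^ks). \]
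By orthogonality, $pq'$ has mean $1$. Since $\sum_{k\geq1}2^{-k}\min\{2,4^kd\}\leq Cd^{1/2}$ for all $d>0$, both norms are $O(K^{-1/2})$.
\end{proof}

With $\ell^2=1+p$ and $a=q$, the metrics $g$ converge to the flat metric in $C^{1/2}$ as $K\to\infty$. By \eqref{eqn:area}, they all have the eigenvalue $\frac14$, which the flat metric does not.

\section{Limits of oscillating metrics and potentials}\label{sec:osc}
We now trade a 3--form for a small change of the metric, a potential for a 3--form, and a dominating metric for a potential.

\subsection{Three--forms from line bundles}

\begin{lemma}\label{lem:three}
Let $g$ be a metric, $V$ a potential, $H$ a 3--form, and $\eps>0$. There is a metric $g'$ with $dv_{g'}=dv_g$ so that
\[ \|g'-g\|_{C^{1/2}}<\eps\qquad\text{and}\qquad\dist\big((g',V),(g,V+H)\big)<\eps. \]
\end{lemma}
\begin{proof}
By a partition of unity, $H$ is a finite sum of forms $f\,dx\wedge dy\wedge du$, where $x,y,u$ are three of the coordinates on a ball $O$ and $f\in C_c^\infty(O)$. Since $g$ and $V$ are arbitrary in the statement, we may remove these summands one at a time. So assume that there is only one.

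By the Gram--Schmidt process, there is an oriented orthonormal coframe $e$ on $O$ with $e^3$ proportional to $du$ and
\[ H=F\,e^1\wedge e^2\wedge du,\qquad F\in C_c^\infty(O). \]
Note that $E_1u=E_2u=0$. Fix $\chi\in C_c^\infty(O)$ equal to $1$ on the support of $F$. For $p,q$ as in Lemma \ref{lem:profile} and $\lambda\geq1$, apply Lemma \ref{lem:line} with
\[ \ell^2=1+\lambda^{-1/2}\chi\,p(\lambda u),\qquad a=-4\lambda^{-1/2}F\,q(\lambda u),\qquad\varphi=\tfrac12a. \]
Let $g_\lambda$ be the metric that makes $\hat e$ orthonormal on $O$ and equals $g$ elsewhere. It has the same volume form as $g$.

The rescaling $p\mapsto\lambda^{-1/2}p(\lambda\,\cdot)$ does not increase the $C^{1/2}$ norm. Moreover, $g_\lambda-g$ is a smooth function of the point and of $(\ell^2-1,a)$, and it vanishes when $\ell^2-1=a=0$. Hence, for small $p$ and $q$,
\[ \|g_\lambda-g\|_{C^{1/2}}\leq C\big(\|p\|_{C^{1/2}}+\|q\|_{C^{1/2}}\big), \]
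with $C$ independent of $p,q,\lambda$. Fix $p$ and $q$ so that the right side is less than $\eps$.

Now let $\lambda\to\infty$, and let $U_\lambda$ be the gauge induced by $\hat E_i\mapsto E_i$. By \eqref{eqn:dual} and $E_1u=E_2u=0$, both $\hat E_i-E_i$ and $\dv_g(\hat E_i-E_i)$ are $O(\lambda^{-1/2})$. By \eqref{eqn:line},
\begin{align*}
\omega(\hat e)&=\omega(e)+(\ell^2-1)\,e^1\wedge e^2\wedge da+O(\lambda^{-1/2})\\
&=\omega(e)-4\,(pq')(\lambda u)\,H+O(\lambda^{-1/2}).
\end{align*}
By Lemma \ref{lem:frame}, $U_\lambda(D_{g_\lambda}+V)U_\lambda^{-1}$ therefore differs from
\[ D_g+V+(pq')(\lambda u)\,H \]
by a first order operator with coefficients $O(\lambda^{-1/2})$. Since $pq'$ has mean $1$, Lemma \ref{lem:average} shows that $g'=g_\lambda$ works for large $\lambda$.
\end{proof}

\subsection{Potentials of higher degree}

\begin{lemma}\label{lem:higher}
Let $g$ be a metric, $V$ a potential, and $\eps>0$. There is a 3--form $H$ with $\dist((g,H),(g,V))<\eps$.
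\end{lemma}
\begin{proof}
Suppose that the top degree in $V$ is $d\geq7$. The part of degree $d$ is a finite sum of forms $\Omega=f\,dx^1\wedge\dots\wedge dx^d$, compactly supported in coordinate balls. It suffices to show that if $V=V_0+\Omega$, then $D_g+V$ is a limit of operators $D_g+V_0+W_\lambda$, where $W_\lambda$ has only components of degrees $3$ and $d-4$. Finitely many such replacements remove all degrees above three.

Put $u=x^1$, and choose an orthonormal coframe with $du=|du|e^1$ and $\Omega=F\,e^1\wedge\dots\wedge e^d$. Let $\chi$ be a cutoff function in the ball that equals $1$ on the support of $F$. Set
\[ \sigma=|du|\gamma_1,\qquad A=\chi|du|\,\gamma_2\gamma_3\gamma_4,\qquad B=F\,\gamma_5\cdots\gamma_d. \]
These three endomorphisms anticommute in pairs, $\sigma$ is skew, and $A$ and $B$ are symmetric. Define
\[ w(s)=A\cos s+B\sin s,\qquad Q(s)=\sigma^{-1}(B\cos s-A\sin s). \]
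Then $Q$ is symmetric, $\sigma\,\partial_sQ=-w$, and the mean of $wQ$ in $s$ is
\[ \tfrac12(A\sigma^{-1}B-B\sigma^{-1}A)=-\sigma^{-1}AB=F\,\gamma_1\cdots\gamma_d, \]
which is Clifford multiplication by $\Omega$.

Let $W_\lambda=\lambda^{1/2}w(\lambda u)$ and $P=1+\lambda^{-1/2}Q(\lambda u)$. Consider the symmetric operator
\[ T_\lambda=P(D_g+V_0+W_\lambda)P=\sum_iP\gamma_iP\,\nabla_{E_i}+PV_0P+\Big(P\sum_i\gamma_i(\nabla_{E_i}P)+PW_\lambda P\Big). \]
The term in parentheses equals
\[ -\lambda^{1/2}Pw+\lambda^{1/2}PwP+O(\lambda^{-1/2})=(wQ)(\lambda u)+O(\lambda^{-1/2}). \]
By Lemma \ref{lem:average}, $(T_\lambda-i)^{-1}\to(D_g+V-i)^{-1}$. Since $P\to1$ uniformly,
\[ (D_g+V_0+W_\lambda-i)^{-1}=P(T_\lambda-iP^2)^{-1}P \]
has the same limit.
\end{proof}

\subsection{Longer metrics from potentials}
Write $g\preceq h$ if for every potential $V$ there are potentials $V_j$ with $D_g+V_j\to D_h+V$. This relation is transitive. By Proposition \ref{prop:cont}, it is preserved under $C^1$ limits of $h$.

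Let $J(r)$ be the mean of $\cos(r\sin s)$ in $s$. This is the Bessel function $J_0$. It is even and analytic, and $J(r)^{-2}=1+\frac12r^2+O(r^4)$. Given three of the coordinates $x,y,u$ on a ball $O$ and a metric $k$, let $\Pi(k)$ be the $k$--orthogonal projection of $TO$ onto the orthogonal complement of $\nabla^ku$ in the span of $\nabla^kx,\nabla^ky,\nabla^ku$. It has rank two and depends smoothly on the value of $k$ at each point.

\begin{lemma}\label{lem:step}
There is $r_0>0$ so that for every metric $k$ and every $r\in C_c^\infty(O)$ with $|r|\leq r_0$,
\[ k\preceq k'\coloneq k+\big(J(r)^{-2}-1\big)\,k(\Pi(k)\,\cdot,\cdot). \]
\end{lemma}
\begin{proof}
Choose an oriented $k$--orthonormal frame on $O$ so that $E_1,E_2$ span the image of $\Pi(k)$. Then $E_1u=E_2u=0$, and
\[ (E_i')=(J(r)E_1,\,J(r)E_2,\,E_3,\dots,E_n) \]
is $k'$--orthonormal. Apply Lemma \ref{lem:line} with $\ell=1$, $a=0$ and $\varphi=r\sin(\lambda u)$. The frame $(\hat E_i)$ is again $k$--orthonormal. Let $U_\lambda$ be the gauge induced by $\hat E_i\mapsto E_i'$, and let $W_\lambda=-\frac12e^1\wedge e^2\wedge d\varphi$. By \eqref{eqn:frame} and \eqref{eqn:line},
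\[ U_\lambda(D_k+W_\lambda)U_\lambda^{-1}=\sum_i\gamma_i\Big(\hat E_i+\tfrac12\dv_{k'}\hat E_i\Big)-\frac14\sum_{i<j<l}\omega(e)(\hat E_i,\hat E_j,\hat E_l)\,\gamma_i\gamma_j\gamma_l. \]
Because $E_1u=E_2u=0$, each coefficient on the right has the form $G(\cdot,\lambda u)$, with $G$ smooth, periodic, and independent of $\lambda$. The mean of $\hat E_i$ is $E_i'$, and the mean of $\dv_{k'}\hat E_i$ is $\dv_{k'}E_i'$. Comparing with \eqref{eqn:frame} for $k'$, we see that the averaged operator is $D_{k'}+H$ for a smooth 3--form $H$ with compact support in $O$.

For a sufficiently small universal $r_0$, the first order part of the difference between these two operators has norm at most $\frac12$. Given a potential $V$, Lemma \ref{lem:average} now yields
\[ D_k+W_\lambda+U_\lambda^{-1}(V-H)U_\lambda\to D_{k'}+V. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:longer}
If $h$ dominates $g$, then $g\preceq h$.
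\end{lemma}
\begin{proof}
Write $h=g(e^{2S}\cdot,\cdot)$ with $S$ symmetric. Condition \eqref{eqn:dom} says that $0\leq2S\leq\tr S$. Replacing $S$ by $S+\delta$ and later letting $\delta\to0$, we may assume that both inequalities are strict, since $n\geq3$. For $s\in[0,1]$, put $k_s=g(e^{2sS}\cdot,\cdot)$. Then $S$ is $k_s$--symmetric, and $\partial_sk_s=2k_s(S\,\cdot,\cdot)$.

We first decompose $S$. By diagonalization, the convex hull of the orthogonal projections of rank two is $\{A:0\leq A\leq1,\ \tr A=2\}$. So at each point of $[0,1]\times M$, the endomorphism $S$ lies in the interior of the cone generated by the $k_s$--orthogonal projections of rank two. It is thus a combination, with strictly positive coefficients, of finitely many such projections that span the symmetric endomorphisms. Each of them is the value of $\Pi(k_s)$ for a suitable choice of coordinates $x,y,u$. Since they span, the decomposition extends to a neighborhood with smooth positive coefficients. Using a partition of unity that consists of squares of smooth functions, we obtain a finite sum
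\[ 4S=\sum_\nu\rho_\nu^2\,\Pi_\nu(k_s),\qquad\rho_\nu\in C_c^\infty([0,1]\times O_\nu). \]
Therefore $k_s$ solves, at each point of $M$, the ordinary differential equation
\begin{equation}\label{eqn:ode}
\partial_sk=\frac12\sum_\nu\rho_\nu^2\;k(\Pi_\nu(k)\,\cdot,\cdot).
\end{equation}

For small $\tau>0$, let $\Phi_{s,\tau}(k)$ be the result of applying Lemma \ref{lem:step} to $k$ once for each $\nu$ in turn, with $r=\sqrt\tau\rho_\nu(s,\cdot)$. Then $k\preceq\Phi_{s,\tau}(k)$. Since $J$ is even and analytic, $\Phi_{s,\tau}(k)$ is a smooth function of $s$, $\tau\geq0$, the point of $M$, and the value of $k$ there. It equals $k$ at $\tau=0$, and its $\tau$--derivative at $\tau=0$ is the right side of \eqref{eqn:ode}.

Thus $\Phi$ is a consistent one--step method for \eqref{eqn:ode}. Differentiating in the point of $M$ gives a consistent method for the induced equation on 1--jets. Take $\tau=1/N$, start from $g$, and apply $\Phi_{s,\tau}$ for $s=0,\tau,\dots,1-\tau$. The error in each step is $O(\tau^2)$, so by the discrete Gronwall inequality the resulting metric $h_N$ satisfies $\|h_N-h\|_{C^1}=O(1/N)$. Since $g\preceq h_N$, we conclude that $g\preceq h$.
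\end{proof}

\section{Dirac spectra under H\"older convergence}\label{sec:main}

\subsection{Flexibility and the threshold}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Let $\eps>0$. By Lemma \ref{lem:longer}, $(h,V)$ is within distance $\eps$ of a pair $(g,V')$. By Lemma \ref{lem:higher}, this pair is within $\eps$ of a pair $(g,H)$ in which $H$ is a 3--form. By Lemma \ref{lem:three}, that pair is within $\eps$ of $(g',0)$, where $dv_{g'}=dv_g$ and $\|g'-g\|_{C^{1/2}}<\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
For $\alpha>\frac12$, use Proposition \ref{prop:cont}. For $\alpha\leq\frac12$, apply Theorem \ref{thm:flex} with $h=4g$ and $V=0$. The limit spectrum is $\frac12\mathrm{spec}(D_g)$. This differs from $\mathrm{spec}(D_g)$, since the smallest absolute value of a nonzero eigenvalue is halved.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gap} and \ref{thm:shift}]
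For Theorem \ref{thm:gap}, apply Theorem \ref{thm:flex} with $V=0$ and with $h$ a large multiple of a metric whose Dirac operator is invertible. For Theorem \ref{thm:shift}, take $h=g$ and $V=\pm c\,dv_g$, where $dv_g$ acts on spinors as $\pm1$.
\end{proof}

\subsection{Limits are never shorter}

\begin{proposition}\label{prop:necessary}
If $g_j\to g$ in $C^0$ and $D_{g_j}\to D_h+V$, then $h\geq g$.
\end{proposition}
\begin{proof}
Choose gauges so that the resolvents $R_j$ of $T_j=U_jD_{g_j}U_j^{-1}$ converge to the resolvent $R$ of $T=D_h+V$. For real $f\in C^\infty(M)$, the commutator $c_j=[T_j,f]$ is a bundle endomorphism of pointwise norm $|df|_{g_j}$. A subsequence converges weak--$*$ in $L^\infty$ to some $c$ with $|c|\leq|df|_g$. Passing to the limit in $[f,R_j]=R_jc_jR_j$ gives $R[T,f]R=RcR$. Since $R$ is injective with dense range, $c=[T,f]$. Hence $|df|_h\leq|df|_g$ for all $f$.
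\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
If $f\geq0$, then $e^{2f}g$ dominates $g$ and Theorem \ref{thm:flex} applies. The converse is Proposition \ref{prop:necessary}.
\end{proof}

\subsection{Density of harmonic spinors}\label{sec:dense}
Approximating a single operator gives only small eigenvalues. To get an exact kernel, we approximate a family of operators and use a degree argument, as in \cite{CdV,Dahl}. From here on we work with the bundle with fiber $\Cl_n$. Its complexification is a sum of complex spinor bundles, so its Dirac operator has a kernel exactly when there is a nonzero harmonic spinor.

Let $\mathcal B$ be a closed ball in a finite dimensional normed space. A \emph{family} consists of odd, $\Cl_n$--linear, self-adjoint operators $T_t$, $t\in\mathcal B$, on a graded real Hilbert space with a right $\Cl_n$--action, whose resolvents are norm continuous in $t$. Two families are \emph{$\eps$--close} if their spaces embed as graded submodules of a common one so that the resolvents at $i$, extended by zero, differ by less than $\eps$ for all $t$. The triangle inequality holds, because two ambient spaces can be glued along a shared submodule.

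We call a family \emph{robust} if, for some $\eps>0$, every family that is $\eps$--close to it has a member with nonzero kernel. Any family sufficiently close to a robust one is robust.

Every $f\in C_0(\R)$ is a uniform limit of polynomials without constant term in $(x\pm i)^{-1}$. Hence, for $\eps$--close families,
\begin{equation}\label{eqn:calculus}
\sup_t\|f(T_t')-f(T_t)\|\to0\qquad\text{as }\eps\to0,
\end{equation}
at a rate that depends only on $f$. In particular, a positive multiple of a robust family is robust.

\begin{lemma}\label{lem:robust}
If $D_g$ is invertible, then there are a metric $h$ on $M$ and potentials $V_t$, continuous in $t$ in the $C^\infty$ topology, so that $D_h+V_t$ is robust.
\end{lemma}
\begin{proof}
Let $X$ be the disjoint union of $(M,g)$ and a flat torus $T^n$ of unit volume with the trivial spin structure. The kernel of its Dirac operator $D$ is the image of the isometric embedding $I:\Cl_n\to L^2$ by constant sections on $T^n$. Choose $\rho>0$ so that all nonzero eigenvalues of $D$ exceed $5\rho$ in absolute value.

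The odd symmetric $\Cl_n$--linear endomorphisms of $\Cl_n$ are exactly the left multiplications by elements of $\Lambda^3\R^n\oplus\Lambda^7\R^n\oplus\cdots$. Let $\mathcal B$ be the ball of radius $\rho$ in this space, in the operator norm. Let $V_t$ be the constant form $t$ on $T^n$ and zero on $M$. Then $T_t=D+V_t$ satisfies $T_tI=It$, and $|T_t|>4\rho$ on the orthogonal complement of the image of $I$.

Let $T_t'$ be sufficiently close to $T_t$. By \eqref{eqn:calculus}, $T_t'$ has no spectrum in $\{2\rho\leq|x|\leq3\rho\}$. Its spectral projection $P_t$ for $[-2\rho,2\rho]$ is even and continuous in $t$. Again by \eqref{eqn:calculus},
\[ \|P_t-II^*\|<1\qquad\text{and}\qquad\|I^*T_t'P_tI-t\|\leq\rho. \]
The continuous map $t\mapsto t-I^*T_t'P_tI$ therefore sends $\mathcal B$ to itself. At a fixed point, given by Brouwer's theorem, we have $(P_tI)^*T_t'(P_tI)=0$. Since $P_tI$ is an isomorphism onto the $T_t'$--invariant image of $P_t$, the operator $T_t'$ vanishes on that image. So $T_t$ is robust.

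The torus $T^n=T^3\times T^{n-3}$ is a spin boundary, because every closed spin 3--manifold is. Thus $X$ is spin bordant to $M$, and Proposition \ref{prop:surgery} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Closedness for $\alpha>\frac12$ follows from Proposition \ref{prop:cont}. For density, fix $g$ and $\eps>0$. We may assume that $D_g$ is invertible. Take $h$ and $V_t$ from Lemma \ref{lem:robust}. After rescaling both, we may assume that $h$ dominates $g$.

We run the proof of Theorem \ref{thm:flex} with the parameter $t$. The metrics and gauges in Lemma \ref{lem:longer} do not depend on the potential. In Lemmas \ref{lem:higher} and \ref{lem:three} we choose the charts and cutoff functions independently of $t$, so the frames and the amplitudes $F$ are continuous in $t$ in the $C^\infty$ topology. The H\"older estimate in Lemma \ref{lem:three} is then uniform in $t$. The convergence of resolvents is also uniform, because Lemma \ref{lem:average} applies along every sequence $(\lambda_j,t_j)$ with $\lambda_j\to\infty$ and $t_j$ convergent. Hence $p$, $q$ and $\lambda$ can be chosen independently of $t$ at each of the finitely many steps.

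We obtain metrics $g_t$ with $\|g_t-g\|_{C^{1/2}}<\eps$ and gauges $U_t$, both continuous in $t$, so that the family $U_tD_{g_t}U_t^{-1}$ is as close as we like to $D_h+V_t$. By robustness, some $D_{g_t}$ has a nonzero kernel.
\end{proof}

\section{Appendix: Surgery and robust families}
The following is a variant of the surgery theorems of \cite{BD,ADH}. The estimate on the neck is adapted from \cite{ADH}.

\begin{proposition}\label{prop:surgery}
Let $X$ be a closed spin manifold that is spin bordant to $M$. If $X$ carries a robust family of the form $D_k+V_t$, then so does $M$.
\end{proposition}
\begin{proof}
\emph{Reduction to one surgery.} Choose a connected spin bordism from $X$ to $M$, and a handle decomposition ordered by index with no handles of index $0$ or $n+1$. The handles of index at most $n-1$ are surgeries of codimension at least two. The handles of index $n$ are 1--handles when read from $M$. Since $M$ is connected, the level below them is the connected sum of $M$ with copies of $S^1\times S^{n-1}$. Surgery on the circles $S^1\times\{\mathrm{pt}\}$, framed compatibly with the spin structure, returns $M$ and has codimension $n-1\geq2$. It therefore suffices to pass from $X$ to the result $X'$ of one spin surgery on a sphere $\Sigma$ of codimension $m\geq2$.

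\emph{The metrics.} Let $r$ be the distance to $\Sigma$. In normal coordinates, $k$ differs from the product metric $k_\Sigma+dr^2+r^2g_{S^{m-1}}$ by a smooth tensor that vanishes on $\Sigma$. Cutting off this tensor at scale $\sigma$ changes $k$ by $O(\sigma)$ in $C^0$ and $O(1)$ in $C^1$, hence by $O(\sigma^{1/4})$ in $C^{3/4}$. By Proposition \ref{prop:cont}, we may assume that $k$ is the product metric on $\{r\leq R\}$ for some $R>0$.

The surgery replaces $\{r\leq R\}$ by $Y\times S^{m-1}$, where $Y$ is a disk with a collar $\Sigma\times[0,R]$ whose boundary is at $r=R$. Extend $k_\Sigma+dr^2$ to a metric $k_Y$ on $Y$. For small $\delta$, choose a smooth function $w$ on $Y$ with $w=r$ on $\{r\geq\delta\}$ and $0<w\leq\delta$ elsewhere. Put
\[ k_\delta=k_Y+w^2g_{S^{m-1}} \]
on $Y\times S^{m-1}$, and $k_\delta=k$ on the rest of $X'$. Then $X$ and $X'$ share the region $\{r\geq\delta\}$. If $Z_\delta$ is its complement in $X'$, both spaces of spinors embed in $L^2(X)\oplus L^2(Z_\delta)$. Let $V_{\delta,t}$ be $V_t$ times a cutoff function that vanishes near $Z_\delta$ and equals $1$ on $\{r\geq2\delta\}$. We show that the family $D_{k_\delta}+V_{\delta,t}$ becomes arbitrarily close to $D_k+V_t$ as $\delta\to0$.

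\emph{The neck estimate.} The metric $w^{-2}k_\delta$ on $Y\times S^{m-1}$ is a product with the unit sphere, which carries its bounding spin structure. So the square of its Dirac operator is at least $(m-1)^2/4\geq\frac14$. By conformal covariance, every spinor $\psi$ supported in the interior of $Y\times S^{m-1}$ satisfies
\begin{equation}\label{eqn:hardy}
\int w^{-1}|\psi|^2\,dv_{k_\delta}\leq4\int w\,|D_{k_\delta}\psi|^2\,dv_{k_\delta}.
\end{equation}

\emph{Convergence.} Let $\delta_j\to0$ and $t_j\to t$, and let $\phi_j$ be unit vectors in the ambient spaces. Let $\psi_j$ be the image of $\phi_j$ under the resolvent of $D_{k_{\delta_j}}+V_{\delta_j,t_j}$. Then $\psi_j$ and $D_{k_{\delta_j}}\psi_j$ are bounded in $L^2$. Multiply $\psi_j$ by a fixed cutoff function that equals $1$ on $\{w\leq R/2\}$, and apply \eqref{eqn:hardy}. This gives
\[ \int_{\{w\leq s\}}|\psi_j|^2\leq Cs\qquad\text{for }\delta_j\leq s\leq R/2. \]
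Together with interior elliptic estimates and Rellich's theorem on $X\setminus\Sigma$, this shows that along a subsequence $\|\psi_j-\psi\|\to0$ for some $\psi\in L^2(X)$. We may also assume that the components of $\phi_j$ in $L^2(X)$ converge weakly to some $\phi$. Then
\[ \langle\psi,(D_k+V_t+i)\zeta\rangle=\langle\phi,\zeta\rangle \]
for all smooth $\zeta$ supported in $X\setminus\Sigma$. These are dense in $H^1$ because $m\geq2$, so $\psi=(D_k+V_t-i)^{-1}\phi$. By compactness, $(D_k+V_{t_j}-i)^{-1}\phi_j$ has the same limit. As the sequences were arbitrary, the resolvents converge in norm, uniformly in $t$. Hence $D_{k_\delta}+V_{\delta,t}$ is robust for small $\delta$.
\end{proof}

\end{document}
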